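# Maximum-length MDS codes in characteristic two are Reed–Solomon codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1955 Segre asked for which $k$ and $q$ every $(q+1)$-arc of $\mathrm{PG}(k-1,q)$ is a normal rational curve. We prove that this holds for every even $q$ and every $5\le k\le q-4$. In general this range cannot be enlarged. The result was previously known only for $k$ or $q+1-k$ up to about $\sqrt q/2$. As a consequence we determine the maximum sum-rank distance (MSRD) codes of largest total length in characteristic two, when dimension and codimension are at least five. We also give a counterexample to the MSRD conjecture of Astore and Zullo.

## 1. Introduction

A linear $[n,k]$ code over $\mathbb F_q$ is *MDS* if every nonzero word has at most $k-1$ zeros. Equivalently, the columns of a generator matrix form an *arc* of $\mathrm{PG}(k-1,q)$: any $k$ of them are independent.

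Evaluating the binary forms of degree $k-1$ at representatives of the $q+1$ points of the projective line, in any order, gives a $[q+1,k]$ MDS code. We call these *Reed–Solomon codes*. Their arcs are the *normal rational curves*. The classes of MDS codes and of Reed–Solomon codes are both closed under duality.

Segre [12] asked how large an arc can be, and when every $(q+1)$-arc is a normal rational curve; see the survey [3]. Astore and Zullo [1] recently took up the length and structure of extremal codes in the sum-rank metric.

For even $q$, Segre's first question was settled in 2026 by Chen and Huang [7], who also report an independent proof by Kumar. An MDS code with $2\le k\le n-2$ has $n\le q+1$, except that $n=q+2$ is possible for $k\in\{3,q-1\}$. That work leaves open the classification of the codes attaining the bound. The best previous results on the classification for even $q$ are the following, together with their duals under $k\mapsto q+1-k$.

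- For $k=3$, the $(q+1)$-arcs are the hyperovals with one point removed. For $q\ge8$ they need not be conics.
- For $k=4$, Casse and Glynn [5] showed that every $(q+1)$-arc is equivalent to $\{(1,t,t^\sigma,t\,t^{\sigma}):t\in\mathbb F_q\}\cup\{(0,0,0,1)\}$, where $\sigma$ generates $\mathrm{Aut}(\mathbb F_q)$. These need not be normal rational curves.
- Every $(q+1)$-arc is a normal rational curve if $k=5$ and $q\ge8$ (Casse and Glynn [6]), or if $k=6$ and $q\ge16$ (Maruta and Kaneta [10]).
- The same holds for $5\le k<\sqrt q/2+11/4$ (Storme and Thas [14], improving on [4]).

We settle all the remaining dimensions.

**Theorem 1.1.** *Let $q$ be even and $5\le k\le q-4$. Every linear $[q+1,k]$ MDS code over $\mathbb F_q$ is a Reed–Solomon code. Equivalently, every $(q+1)$-arc of $\mathrm{PG}(k-1,q)$ is a normal rational curve.*

Together with [5] and [7], this classifies the longest MDS codes in characteristic two for all $4\le k\le q-3$. Only the classification of hyperovals and their duals remains.

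We do not treat odd $q$. There the statement fails for $(q,k)=(9,5)$ by Glynn's example [8]; see [2, 3] for positive results. Theorem 1.1 shows that no such example exists in characteristic two. Section 6 contains the results on sum-rank codes.

**Method and credit.** The proofs of the length bound project the arc to a plane and bound a space of "lifts", using a Gorenstein colon ideal in three variables. Lemma 2.2 and Proposition 2.3(a) are a version of this mechanism of Chen–Huang and Kumar, as described in [7]. We give short proofs in the form we need.

The new part is the case of equality. We show that equality forces linear syzygies in the colon ideal, and that these produce *multipliers* for coordinatewise products of codes. Comparing the multipliers of different projections shows that each plane projection either lies on a conic or satisfies a degeneracy condition (Section 4). Section 5 excludes the degenerate case.

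**Conventions.** In Sections 2–5, $F=\mathbb F_q$ with $q\ge16$ even, and $h=q/2$. The map $\alpha\mapsto\sqrt\alpha=\alpha^h$ is an automorphism of $F$, and we apply it coordinatewise to vectors, functions and subspaces. The map $\alpha\mapsto\alpha^{h-1}$ is a multiplicative permutation of $F$.

Products of functions are pointwise. For spaces of functions, $UV$ is the span of the products $uv$ with $u\in U$ and $v\in V$. A *conic* is always nondegenerate. A nonzero ternary quadratic form that vanishes at five points of an arc defines a conic.

## 2. Lifts of a plane arc

In this section $K\subset F^3$ is a set of $n$ vectors, any three of which are independent. Let $E$ be the space of linear functions on $K$, with coordinate functions $e_1,e_2,e_3$. For $a\in K$, let $E_a$ be the two-dimensional subspace of functions vanishing at $a$.

Put $R=F[X_1,X_2,X_3]$, and let $\ell_a$ be the line $a\cdot X=0$. The lines $\ell_a$ and $\ell_s$ meet in the *node* $a\times s=s\times a$. Each line carries $n-1$ distinct nodes. An identity "on $\ell_a$" always means an identity of binary forms.

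**Lemma 2.1.**

(a) *A form of degree at most $n-2$ that vanishes at every node is zero.*

(b) *Forms of degree $j$ on the lines $\ell_a$ that agree at the nodes are the restrictions of a single form in $R_j$.*

*Proof.* In (a), the form vanishes on each of the $n$ lines, so it is zero.

For (b), suppose $G$ has the required restrictions on some of the lines. On the next line, the error vanishes at the nodes shared with the earlier lines. It is therefore the restriction of a multiple of the product of their equations. Add this multiple to $G$ and continue. ∎

Call $w:K\to F$ *regular at $a$* if it agrees on $K\setminus\{a\}$ with a form of degree $h$ in a basis of $E_a$. Equivalently, there is a form $g$ of degree $h$ on $\ell_a$ with $w(s)=g(a\times s)$ for all $s\ne a$. Define the spaces of *lifts* and *multipliers* by
$$\Lambda(K)=\{w: w\text{ is regular at every }a\in K\},\qquad M(K)=\{\mu\in F^K:\mu E\subseteq\Lambda(K)\}.$$
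These spaces do not depend on the coordinates in $F^3$. Rescaling the vectors of $K$ by a nowhere zero function $\lambda$ multiplies $E$ by $\lambda$ and $\Lambda(K)$ by $\sqrt\lambda$.

**Lemma 2.2.** $\sqrt E\subseteq\Lambda(K)$.

*Proof.* Fix $a\in K$ and choose coordinates with $a=(0,0,1)$. The functions $\sqrt{e_1}=e_1^h$ and $\sqrt{e_2}=e_2^h$ are regular at $a$, so only $\sqrt{e_3}$ needs an argument. Put
$$W=X_1^qX_2X_3+X_1X_2^qX_3+X_1X_2X_3^q .$$
Its gradient is $(X_1^q,X_2^q,X_3^q)\times X$. Along the line spanned by $u,v\in F^3$, this is a multiple of $u\times v$. So both partial derivatives of the restriction of $W$ to that line vanish, and the restriction is a square.

The square roots on the lines $\ell_s$ agree at the nodes. By Lemma 2.1(b) there is $G\in R_{h+1}$ such that $W+G^2$ vanishes on every $\ell_s$. Since $W$ vanishes on $\ell_a$, we have $G=X_3G_1$ with $G_1\in R_h$. For $s\neq a$, the form
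$$(W+G^2)/X_3=X_1^qX_2+X_1X_2^q+X_3G_1^2+X_1X_2X_3^{q-1}$$
vanishes on $\ell_s$. Hence its gradient at $p=a\times s=(s_2,s_1,0)$ is a multiple of $s$. That gradient is $(s_1,s_2,G_1(p)^2)$, and $(s_1,s_2)\ne(0,0)$. Therefore $\sqrt{s_3}=G_1(a\times s)$. ∎

We use Stanley's theorem [13, Theorem 4.2]; see also [15]. Over any field, let $R/J$ be a graded Artinian Gorenstein quotient of a polynomial ring in three variables, with socle degree $\delta$. Then its Hilbert function is symmetric about $\delta/2$ and nondecreasing up to $\delta/2$. In particular,
$$\dim(R/J)_{j-1}\le\dim (R/J)_j\qquad\text{for }j\le(\delta+1)/2. \tag{1}$$

**Proposition 2.3.** *Let $n=q-d$ with $1\le d\le h-3$.*

(a) $\dim\Lambda(K)\le d+4$.

(b) *If $d\le h-4$ and $\dim\Lambda(K)=d+4$, then $\dim M(K)\ge d$.*

(c) *If $\mu\in M(K)$, $0\ne\gamma\in E$ and $\mu\gamma\in\sqrt E$, then $\mu$ is a scalar multiple of $\gamma^{h-1}$.*

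*Proof.* Write $X^{[h]}=(X_1^h,X_2^h,X_3^h)$. Its entries form a regular sequence, so every $H\in R^3$ with $H\cdot X^{[h]}=0$ has the form $X^{[h]}\times V$ with $V\in R^3$. Put
$$P=\prod_{a\in K}(a\cdot X),\qquad J=(X_1^h,X_2^h,X_3^h):P .$$

*From lifts to $J_d$.* Let $w\in\Lambda(K)$. By Lemmas 2.1 and 2.2 there is a unique $H_w\in R_h^3$ such that
$$H_w(a\times s)=w(a)\sqrt s+w(s)\sqrt a\qquad(a\ne s). \tag{2}$$
It depends linearly on $w$. Comparing values at the $n-1>h$ nodes of $\ell_a$ gives
$$\sqrt a\times H_w=w(a)\,X^{[h]}\qquad\text{on }\ell_a. \tag{3}$$

It follows that $H_w\cdot X^{[h]}=0$ on $\ell_a$. If $w(a)\ne0$, take the dot product of (3) with $H_w$. If $w(a)=0$, then $H_w$ is parallel to $\sqrt a$ on $\ell_a$, and $\sqrt a\cdot X^{[h]}=(a\cdot X)^h$. Hence
$$H_w\cdot X^{[h]}=P\,\Psi_w\qquad\text{with }\Psi_w\in J_d .$$

If $w(s)=v\cdot\sqrt s$ with $v\in F^3$, then $H_w=X^{[h]}\times v$, as one checks at the nodes. Conversely, if $\Psi_w=0$ then $H_w=X^{[h]}\times v$ for some $v\in F^3$, and (3) gives $w(a)=v\cdot\sqrt a$. So the linear map $w\mapsto\Psi_w$ has kernel $\sqrt E$.

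*The size of $J$.* We claim that $J_{d-1}=0$. Suppose $H\in R_{h-1}^3$ and $P$ divides $H\cdot X^{[h]}$. Parametrize $\ell_a$ as $\xi u+\eta v$ with $u,v\in F^3$. On this line,
$$\xi^h\,(H\cdot\sqrt u)+\eta^h\,(H\cdot\sqrt v)=0.$$
Since $\deg H<h$, both dot products vanish, so $H$ is parallel to $\sqrt a$ on $\ell_a$. At the node $a\times s$ it is parallel to both $\sqrt a$ and $\sqrt s$, so it vanishes there. Lemma 2.1(a) gives $H=0$, which proves the claim.

In particular $J\ne R$. The complete intersection $R/(X_1^h,X_2^h,X_3^h)$ has socle degree $3h-3$. Hence $R/J$ is Artinian Gorenstein with socle degree $3h-3-n=h+d-3$. Since $\dim(R/J)_{d-1}=\binom{d+1}2$, inequality (1) gives
$$\dim J_d\le d+1,\qquad\text{and}\qquad \dim J_{d+1}\le 2d+3\ \text{ if }d\le h-4 .$$
The first inequality proves (a).

*Proof of (b).* The map $\Lambda(K)^3\to J_{d+1}$ given by $(w_i)\mapsto\sum X_i\Psi_{w_i}$ has a kernel of dimension at least $3(d+4)-(2d+3)=d+9$. For a triple in this kernel, $\sum X_iH_{w_i}$ is orthogonal to $X^{[h]}$. It therefore lies in $X^{[h]}\times R_1^3$, a space of dimension at most $9$. So the triples with $\sum X_iH_{w_i}=0$ form a space of dimension at least $d$.

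For such a triple, (3) shows that $\sum w_i(a)X_i$ vanishes on $\ell_a$. Thus $(w_1(a),w_2(a),w_3(a))=\mu(a)\,a$ for a scalar $\mu(a)$. Then $w_i=\mu e_i$, so $\mu$ lies in $M(K)$ and determines the triple.

*Proof of (c).* For $\mu\in M(K)$, the vector $\sum X_iH_{\mu e_i}$ vanishes at every node by (2). Its degree is $h+1\le n-2$, so it is zero. Choose coordinates with $\gamma=e_3$, and write $(\mu e_3)(s)=v\cdot\sqrt s$. Then
$$X_1H_{\mu e_1}+X_2H_{\mu e_2}=X_3\,(X^{[h]}\times v).$$
Evaluating at $p=(0,0,1)$ gives $v=(0,0,c)$ for some $c\in F$. Hence $\mu(a)=c\,a_3^{h-1}$ whenever $a_3\ne0$.

The right side is now $cX_3(X_2^h,X_1^h,0)$, which vanishes to order at least two at $p$. So $H_{\mu e_1}(p)=H_{\mu e_2}(p)=0$. If $a_3=0$, then $p\in\ell_a$, and (3) gives $\mu(a)a_1=\mu(a)a_2=0$. Thus $\mu(a)=0$, and $\mu=c\gamma^{h-1}$ on all of $K$. ∎

Fix $a\in K$ and put $S=K\setminus\{a\}$. A *tangent* at $a$ is an element $\tau\in E_a$ with no zero on $S$, taken up to scalars. There are $q+2-n$ tangents. For each of them, choose $m\in E_a\setminus F\tau$ and put
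$$u_\tau=m^2/\tau\in F^S .$$
Another choice of $m$ changes $u_\tau$ only by a nonzero factor and an element of $E_a$.

**Lemma 2.4.** *Let $n=q-d$ with $1\le d\le h-3$.*

(a) *Suppose $K$ lies on a conic, and let $a\in K$. There is a tangent $\tau_a$ at $a$ with $E|_S=E_a|_S+Fu_{\tau_a}$. The space $\Lambda(K)$ is spanned by $\sqrt E$ and the functions $\sqrt{u_\tau}$ for $\tau\ne\tau_a$, extended by zero at $a$.*

(b) *Suppose $d\le h-4$ and $\Lambda(K)\ne\sqrt E$. If all but at most two points of $K$ lie on a conic, then all of them do.*

*Proof.* (a) After changing coordinates and rescaling, $a=(0,0,1)$ and the other points are $(1,z,z^2)$. Identify $S$ with the set of these $z\in F$. The tangents are $\tau_a=1$ and $z+b$ for the $d+1$ elements $b\in F\setminus S$. The corresponding functions $u_\tau$ are $z^2$ and $1/(z+b)$. The $d+4$ functions
$$1,\quad z,\quad z^2,\quad 1/(z+b)\quad(b\in F\setminus S) \tag{4}$$
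are independent on $S$, because clearing denominators gives polynomials of degree at most $d+3<|S|$.

By Proposition 2.3(a), it suffices to show that the square root of $1/(z+b)$, extended by zero at $a$, is a lift. It is regular at $a$, since it equals $(z+b)^{h-1}$ on $S$. For $c\in S$, the linear functions $x=e_2+ce_1$ and $y=e_3+(b+c)e_2+bc\,e_1$ vanish at $c$. Put
$$v_{b,c}=\frac{x^2y^{q-2}+e_1}{b+c}.$$
This function equals $1/(z+b)$ on $S\setminus\{c\}$ and vanishes at $a$. Its square root is a combination of $xy^{h-1}$ and $\sqrt{e_1}$, so it is regular at $c$ by Lemma 2.2.

(b) At least $h+2$ points of $K$ lie on the conic. A point off the conic, other than its nucleus, lies on one tangent line and $h$ secants of the conic. An arc containing such a point has at most $h+1$ points on the conic. So if the claim fails, then $K=K'\cup\{\nu\}$, where $K'$ lies on the conic and $\nu$ is its nucleus.

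Use the notation of (a) for $K'$, with $\nu=(0,1,0)$. Let $w\in\Lambda(K)$. After subtracting an element of $\sqrt E$, part (a) gives $w(a)=0$ and $w^2=\sum_b\lambda_b/(z+b)$ on $S$.

For $c\in S$, the functions $w$ and $\sqrt{\sum_b\lambda_bv_{b,c}}$ on $K$ are regular at $c$. They agree on $K'\setminus\{c\}$, which has more than $h$ points, so they agree at $\nu$. Since $v_{b,c}(\nu)=1/(b+c)^2$, we obtain
$$w(\nu)=\sum_b\frac{\sqrt{\lambda_b}}{c+b}\qquad\text{for all }c\in S .$$
The independence of (4) forces $w=0$. Hence $\Lambda(K)=\sqrt E$, a contradiction. ∎

## 3. Multipliers of shortened codes

Let $C\subseteq F^\Omega$ be a $[q+1,k]$ MDS code with $5\le k\le q-4$. By duality we may assume $k\le h$. The case $k=5$ is the theorem of Casse and Glynn [6] quoted in the introduction. Until the end of Section 5 we therefore assume
$$6\le k\le h .$$

Put $D=\sqrt C$, which is also a $[q+1,k]$ MDS code. For $T\subset\Omega$, let $C_T$ and $D_T=\sqrt{C_T}$ be the subcodes vanishing on $T$. A word is determined by any $k$ of its coordinates. We use this to identify words with their restrictions to sets of at least $k$ coordinates.

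The letter $B$ always denotes a subset of size $k-3$, and $K=\Omega\setminus B$. A basis of $C_B$ turns $K$ into a plane arc with $E=C_B$. It has $q-d\ge h+4\ge12$ points, where $d=k-4\le h-4$.

The letter $A$ always denotes a subset of size $k-2$, and $S=\Omega\setminus A$. Thus $|S|=q+3-k\ge h+3$. For a basis $x,y$ of $C_A$, the points $(x(s):y(s))$ with $s\in S$ are distinct. Let $\mathcal P_j$ be the space of forms of degree $j$ in $x,y$. For $j<|S|$ we identify it with a subspace of $F^S$. Note that $D_A=\langle x^h,y^h\rangle$.

For $T=A$ or $T=B$, define
$$M_T=\{\mu\in F^{\Omega\setminus T}:\ \mu\,C_T\subseteq D|_{\Omega\setminus T}\}.$$
If $\mu\in M_T$ and $l\in C_T$, then $\mu l$ extends uniquely to a word of $D$, so it has a value at each $b\in T$. This defines linear maps
$$\varepsilon_b^T:M_T\to C_T^*,\qquad \varepsilon^T_b(\mu)(l)=(\mu l)(b)\qquad(b\in T).$$

**Lemma 3.1.** *For every $A$ we have $D|_S\subseteq\mathcal P_h$. For every $B$ we have $D|_K=\Lambda(K)$, $M_B=M(K)$ and $\dim M_B\ge k-4$.*

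*Proof.* The code $C$ is the sum of the subcodes $C_{A\setminus\{b\}}$ with $b\in A$. Lemma 2.2, applied to the plane arc $S\cup\{b\}$ at the point $b$, gives $D_{A\setminus\{b\}}|_S\subseteq\mathcal P_h$. This proves the first claim.

Taking $A=B\cup\{a\}$ for each $a\in K$ gives $D|_K\subseteq\Lambda(K)$. Since $\dim D=d+4$, the rest follows from Proposition 2.3(a) and (b). ∎

**Lemma 3.2.** *For every $A$ the following hold.*

(a) *$M_A\subseteq\mathcal P_{h-1}$, and a nonzero element of $M_A$ has at most $k-2$ zeros on $S$.*

(b) *$\dim M_A\le k-2$ and $\dim(C_AD)\ge k+2$.*

(c) *If $\dim M_A<k-2$, then $\varepsilon_b^A$ has rank at most one for every $b\in A$.*

*Proof.* (a) If $\mu x=g_1$ and $\mu y=g_2$ with $g_i\in\mathcal P_h$, then $yg_1=xg_2$ as forms. So $\mu\in\mathcal P_{h-1}$. If $\mu\neq0$, choose a nonzero $l\in C_A$ vanishing at a point of $S$ where $\mu$ does not. Then $\mu l$ is a nonzero form, hence a nonzero word of $D$. It has one more zero on $S$ than $\mu$, and at most $k-1$ zeros in all.

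(b) The subspace $xM_A$ of $D$ does not contain $y^h$, so $\dim M_A<k\le h$. The forms $(x+cy)^{h-1}=\sum_i c^ix^{h-1-i}y^i$ with $c\in F$ span the $h$-dimensional space $\mathcal P_{h-1}$. So some nonzero $l\in C_A$ has $l^{h-1}\notin M_A$.

Every element of $D_A$ is the $h$-th power of a linear form. Hence $\mu l\in D_A$ forces $\mu\in Fl^{h-1}$. Multiplication by $l$ therefore embeds $M_A$ in $D/D_A$, which has dimension $k-2$.

The map $D^2\to C_AD$ given by $(g_1,g_2)\mapsto yg_1+xg_2$ is onto, with kernel $\{(\mu x,\mu y):\mu\in M_A\}$. So $\dim(C_AD)=2k-\dim M_A\ge k+2$.

(c) Restriction to $S$ maps $M_{A\setminus\{b\}}$ into $\ker\varepsilon_b^A$. It is injective, because a word of $D$ vanishing on $S$ is zero. By Lemma 3.1 the kernel has dimension at least $k-4$, while $\dim M_A\le k-3$. ∎

## 4. A dichotomy for plane projections

Fix $B$, with $K=\Omega\setminus B$ and $E=C_B$. In this section all functions are defined on $K$ or its subsets.

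**Proposition 4.1.** *Either $K$ lies on a conic or $\dim(ED)\le k+3$.*

For $a\in K$ write $M_a=M_{B\cup\{a\}}$, and call $a$ *full* if $\dim M_a=k-2$. Since $\Lambda(K)=D\neq\sqrt E$, the proposition follows from Lemma 2.4(b) and the next two lemmas.

**Lemma 4.2.** *If three points of $K$ are not full, then all but at most two points of $K$ lie on a conic.*

*Proof.* Let $b\in B$, and consider $\varepsilon_b=\varepsilon_b^B:M_B\to E^*=F^3$. Its composition with $F^3\to F^3/Fa=E_a^*$ factors through $\varepsilon_b^{B\cup\{a\}}$. If $a$ is not full, this composition has rank at most one by Lemma 3.2(c). If $\varepsilon_b$ had rank at least two, its image would therefore be a two-dimensional space containing three independent vectors of $K$. So every $\varepsilon_b$ has rank at most one.

For $\mu\in M_B$, put $B(\mu)=\{b\in B:\varepsilon_b(\mu)\ne0\}$. The $\gamma\in E$ with $\mu\gamma\in D_B=\sqrt E$ form a space of dimension at least $3-|B(\mu)|$. If $\mu\ne0$, Proposition 2.3(c) shows that this space has dimension at most one, because $\gamma^{h-1}$ determines $\gamma$. Hence $|B(\mu)|\ge2$ for $\mu\neq0$. If $|B(\mu)|=2$, then $\mu=\gamma^{h-1}$ for some $\gamma\in E$.

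Since $|B|=k-3\ge3$, we can choose distinct $b_1,b_2,b_3\in B$. The $\mu$ with $B(\mu)\subseteq\{b_1,b_2,b_3\}$ form a space of dimension at least $(k-4)-(k-6)=2$. In a two-dimensional subspace of it, choose nonzero $\mu_i$ with $\varepsilon_{b_i}(\mu_i)=0$ for $i=1,2,3$.

The sets $B(\mu_i)$ are the three two-element subsets of $\{b_1,b_2,b_3\}$. So the $\mu_i$ are pairwise independent, and we may scale them to have sum zero. Write $\mu_i=\gamma_i^{h-1}$, where the $\gamma_i\in E$ are pairwise independent. Squaring gives
$$\gamma_1^{q-2}+\gamma_2^{q-2}+\gamma_3^{q-2}=0\qquad\text{on }K. \tag{5}$$

At least $|K|-6\ge6$ points of $K$ have $\gamma_1\gamma_2\gamma_3\ne0$. By (5), they are zeros of the nonzero quadratic form $\gamma_1\gamma_2+\gamma_2\gamma_3+\gamma_3\gamma_1$. This form therefore defines a conic, and in particular the $\gamma_i$ are linearly independent.

At any other point of $K$, one $\gamma_i$ vanishes and (5) makes the other two equal. Such a point lies on the line $\gamma_1+\gamma_2+\gamma_3=0$, which contains at most two points of $K$. ∎

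The next proof uses the fact that a code stable under multiplication by a function splits along the level sets of that function, as in [11].

**Lemma 4.3.** *If at most two points of $K$ are not full and $\dim(ED)\ge k+4$, then all but at most two points of $K$ lie on a conic.*

*Proof.* Let $\mathcal K$ be the space of maps $\kappa:K\to F^3$ whose three coordinates lie in $D$ and which satisfy $\kappa(s)\cdot s=0$ for all $s$. It is the kernel of the surjection $D^3\to ED$, so
$$\dim\mathcal K\le 3k-(k+4)=2k-4 .$$

For $a\in K$ and $\mu\in M_a$, the map $s\mapsto\mu(s)\,(a\times s)$ on $K\setminus\{a\}$ extends uniquely to an element $\kappa_{a,\mu}\in D^3$. The word $\kappa_{a,\mu}\cdot a$ vanishes away from $a$, so it also vanishes at $a$. Thus $\kappa_{a,\mu}\in\mathcal K$. These elements form a subspace $\mathcal K_a\cong M_a$.

For distinct $a,b,s$, the vectors $a\times s$ and $b\times s$ are independent. So an element of $\mathcal K_a\cap\mathcal K_b$ vanishes on $K\setminus\{a,b\}$, and is zero. Consequently
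$$\mathcal K=\mathcal K_a\oplus\mathcal K_b\qquad\text{for distinct full points }a,b. \tag{6}$$

*Claim. For any four full points $a,b,c,g$, the arc $K$ is covered by at most two conics through these four points.*

Put $Y=K\setminus\{a,b,c,g\}$, so that $|Y|=q-k\ge k$. Write $[uvs]=\det(u,v,s)$. Given $\mu\in M_c$, use (6) to write $\kappa_{c,\mu}=\kappa_{a,\alpha}+\kappa_{b,\beta}$. Taking the dot product with $b$ gives
$$\alpha(s)=\mu(s)\,\frac{[bcs]}{[abs]}\qquad(s\in Y).$$
Now decompose $\kappa_{a,\alpha}$ in $\mathcal K_c\oplus\mathcal K_g$. In the same way, we obtain an element of $M_c$ that equals $\alpha(s)[gas]/[cgs]$ on $Y$. Hence $V=M_c|_Y$ is stable under multiplication by
$$\theta(s)=\frac{[bcs]\,[gas]}{[abs]\,[cgs]} .$$

Let $Y_1,\dots,Y_r$ be the nonempty level sets of $\theta$. Each lies on a conic through $a,b,c,g$. Their indicator functions are polynomials in $\theta$, so $V=V_1\oplus\dots\oplus V_r$ with $V_i$ supported on $Y_i$.

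By Lemma 3.2(a), $\dim V=k-2$ and a nonzero element of $V$ has at most $k-2$ zeros. In particular $V$ has no element of weight one, so $|Y_i|\ge\dim V_i+1$ for every $i$. Choose $i$ with $V_i\neq0$, and a nonzero element of $V_i$ with at least $\dim V_i-1$ zeros on $Y_i$. Its number of zeros on $Y$ is at least
$$\dim V_i-1+\sum_{j\ne i}(\dim V_j+1)=k-4+r .$$
Therefore $r\le2$, which proves the claim.

By the claim, some conic $\Gamma$ contains at least $4+|Y|/2\ge8$ points of $K$. Suppose a full point $g$ lies off $\Gamma$, and choose three full points $a,b,c$ on $\Gamma$. A conic through $a,b,c,g$ meets $\Gamma$ in at most one further point. The claim then gives $|K\cap\Gamma|\le5$, a contradiction. So every full point lies on $\Gamma$. ∎

## 5. Proof of Theorem 1.1

Fix one set $A$ of size $k-2$, with complement $S$ and a basis $x,y$ of $C_A$. For every $a\in A$, the plane arc $S\cup\{a\}$ has $E_a=C_A$. So these arcs share the same $k-2$ tangents $\tau\in C_A$ and the same functions $u_\tau\in F^S$. Define
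$$\mathcal Z=\{v\in F^S:\ vx^h,\ vy^h\in\mathcal P_{h+1}\}.$$
This space contains $C_A$ and does not depend on the basis $x,y$.

**Lemma 5.1.** *No $u_\tau$ lies in $\mathcal Z$, and $C|_S\not\subseteq\mathcal Z$.*

*Proof.* Both statements are invariant under rescaling the coordinates of $C$. Take $x=\tau$ and let $y$ be another tangent. Rescale so that $x=1$ on $S$, and use $z=y$ to identify $S$ with a subset of $F\setminus\{0\}$. Then $\mathcal P_j$ consists of the polynomials in $z$ of degree at most $j$.

We may take $u_\tau=z^2$. Since $|S|\ge h+3$, the function $z^{h+2}$ is not in $\mathcal P_{h+1}$. So $u_\tau\notin\mathcal Z$.

For the second statement, put $\rho=h+2-k$. Then $2\le\rho\le h-4$, $|S|=h+\rho+1$, and
$$\dim (C|_S)^\perp=|S|-k=2\rho-1 .$$
Let $f(z)=\prod_{b\in F\setminus S}(z+b)$. It has degree $k-3$ and a simple root at $0$. A polynomial of degree at most $q-2$ sums to zero over $F$, so
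$$\sum_{z\in S}f(z)\varphi(z)=0\qquad\text{for }\varphi\in\mathcal P_{h+\rho-1}. \tag{7}$$
Since $D|_S\subseteq\mathcal P_h$, it follows that $fz^i\perp D|_S$ for $0\le i\le\rho-1$. Squaring gives $f^2z^{2i}\perp C|_S$ for the same $i$.

Suppose $C|_S\subseteq\mathcal Z$. Then (7) also shows that $fz^j$ and $fz^{h+j}$ are orthogonal to $C|_S$ for $0\le j\le\rho-2$. Take $i=\lfloor(\rho-1)/2\rfloor$, so that $i+1\le\rho-1$. Consider the $2\rho$ polynomials
$$z^j,\quad z^{h+j}\quad(0\le j\le\rho-2),\qquad fz^{2i},\quad fz^{2i+2}.$$
Their orders at $0$ are distinct, because $\rho-1\le2i+1<2i+3\le\rho+2<h$. Their degrees are at most $h+\rho-2<|S|$. So they are independent on $S$. Multiplying them by $f$ gives $2\rho$ independent elements of $(C|_S)^\perp$, a contradiction. ∎

For $a\in A$, choose $v_a\in C_{A\setminus\{a\}}$ with $v_a(a)\neq0$. The words $x$, $y$ and $v_a$ $(a\in A)$ form a basis of $C$. Let $A_1$ be the set of $a\in A$ for which the plane arc $S\cup\{a\}$ lies on a conic.

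**Step 1: if $a\notin A_1$, then $v_a|_S\in\mathcal Z$.** Put $E=C_{A\setminus\{a\}}$. By Proposition 4.1, $\dim(ED)\le k+3$. The elements of $ED$ vanishing at $a$ form a proper subspace, of dimension at most $k+2$. This subspace contains $C_AD$, so it equals $C_AD$ by Lemma 3.2(b). It also contains $v_ax^h$ and $v_ay^h$. Since $C_AD\subseteq\mathcal P_{h+1}$ on $S$, the claim follows.

**Step 2: $A_1=A$.** By Step 1 and Lemma 5.1, $A_1$ is not empty. For $a\in A_1$, Lemmas 3.1 and 2.4(a) describe the restriction of $C$ to $S\cup\{a\}$ completely. They give three facts.

- The functions $x$, $y$ and the $k-2$ functions $u_\tau$ form a basis of $C|_S$.
- Modulo $C_A$, the function $v_a|_S$ is a nonzero multiple of $u_{\tau_a}$.
- Every word of $C$ vanishing at $a$ has $u_{\tau_a}$-coefficient zero.

In particular, the tangents $\tau_a$ with $a\in A_1$ are distinct. The words $v_b$ with $b\in A\setminus A_1$ lie in the span of $C_A$ and the remaining $|A\setminus A_1|$ functions $u_\tau$. By counting dimensions, these words together with $C_A$ span that whole space. Step 1 then puts every remaining $u_\tau$ in $\mathcal Z$. By Lemma 5.1 there are none, so $A_1=A$.

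**Step 3: $C$ is a Reed–Solomon code.** The map $a\mapsto\tau_a$ is now a bijection from $A$ to the set of tangents. After scaling each $v_a$ and adding an element of $C_A$, we have $v_a|_S=u_{\tau_a}$.

Assign to $s\in S$ the point $(x(s):y(s))$, and to $a\in A$ the zero of the binary linear form $\tau_a$. This identifies $\Omega$ with the projective line. Multiply each coordinate $s\in S$ by $\Pi(s)\neq0$, where $\Pi=\prod_{a\in A}\tau_a$. On $S$, our basis of $C$ becomes
$$\Pi x,\qquad \Pi y,\qquad \Pi u_{\tau_a}\quad(a\in A).$$
These are $k$ independent binary forms of degree $k-1$.

At the zero of $\tau_a$, the only one of these forms that does not vanish is $\Pi u_{\tau_a}$. At the coordinate $a$, the only basis word that does not vanish is $v_a$. So after rescaling each coordinate $a\in A$, the code consists of the evaluations of all binary forms of degree $k-1$ on the projective line. Thus $C$ is a Reed–Solomon code, in the usual generalized sense that allows nonzero column multipliers, and its arc is a normal rational curve. ∎

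## 6. Sum-rank codes

We follow the notation of [1]. Let $Q=q^m$ and $N=n_1+\dots+n_t$, with $1\le n_i\le m$. Split a word of $\mathbb F_Q^N$ into blocks of lengths $n_1,\dots,n_t$. Its *sum-rank weight* is the sum, over the blocks, of the dimension of the $\mathbb F_q$-span of the entries in the block.

An $\mathbb F_Q$-linear code of dimension $k$ is *MSRD* if its minimum weight is $N-k+1$. Every MSRD code is MDS. For odd $Q$ and $k=3$, Astore and Zullo [1, §4] show that an MSRD code with $N=Q+1$ is a Reed–Solomon code with all blocks of length one. Theorem 1.1 gives this conclusion in characteristic two whenever dimension and codimension are at least five.

**Corollary 6.1.** *Let $Q$ be even. An MSRD code with $\min\{k,N-k\}\ge5$ has $N\le Q+1$. If $N=Q+1$, then every block has length one and the code is a Reed–Solomon code.*

*Proof.* The inequality follows from [7]. Suppose $N=Q+1$. By Theorem 1.1, the columns of a generator matrix form a normal rational curve.

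Suppose two columns $g_1,g_2$ lie in the same block. Replacing $g_1$ by $g_1+g_2$ preserves sum-rank weights, so the new columns also form a normal rational curve. The two curves share $Q\ge k+2$ points, and $k+2$ points of an arc lie on only one normal rational curve. So a single curve contains the three collinear points $g_1$, $g_2$, $g_1+g_2$, which is impossible. ∎

The MSRD conjecture of [1, §6.5] proposes a stronger, weighted bound: if $\min\{k,N-k\}\ge4$, then
$$\sum_{i=1}^t\frac{q^{n_i}-1}{q-1}\le Q+1 .$$
For blocks of length one and even $Q$, this holds by [7], and Theorem 1.1 together with [5] determines all cases of equality. For general block lengths the conjecture is false.

**Proposition 6.2.** *For $q=2$ and $m=5$, there is an MSRD code of dimension $5$ with block lengths $(5,1,1,1,1,1)$. It has $\min\{k,N-k\}=5$, and the sum above equals $36>33=Q+1$.*

*Proof.* Let $\beta_1,\dots,\beta_5$ be a basis of $\mathbb F_{32}$ over $\mathbb F_2$. To $f(X)=\sum_{i=0}^4f_iX^{2^i}\in\mathbb F_{32}[X]$ associate the word
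$$\bigl(f(\beta_1),\dots,f(\beta_5)\mid f_0\mid f_1\mid f_2\mid f_3\mid f_4\bigr).$$

Suppose $f$ has exactly $w\ge1$ nonzero coefficients. Every nonempty subset of $\mathbb Z/5\mathbb Z$ is an arithmetic progression with nonzero difference. So, as a map on $\mathbb F_{32}$, $f$ is a field automorphism followed by a nonzero operator $\sum_{j=0}^{w-1}c_j\sigma^j$, where $\sigma$ generates $\mathrm{Gal}(\mathbb F_{32}/\mathbb F_2)$.

The kernel of such an operator has $\mathbb F_2$-dimension at most $w-1$. This is the standard bound behind generalized Gabidulin codes; see [9]. The word therefore has weight at least $(6-w)+w=6=N-k+1$. ∎
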